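\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}

\newtheorem{Thm}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{Prop}[Lm]{Proposition}

\title{On Chirikov diffusion in the stochastic sea of the standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix any sufficiently large parameter $k$ in the standard map. We prove that the mean square displacement of the momentum after $n$ steps is at least $(1-O(1/\log k))k^2n/2$ for every $n$. This is the rate predicted by Chirikov. Almost every orbit in an ergodic component of area $1-O(1/\log k)$ satisfies the lower half of the law of the iterated logarithm with the same rate. On this component the momentum splits into a part that converges to a Brownian motion, with diffusion coefficient $(1+O(1/\log k))k^2/2$, and an asymptotically independent remainder.
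\end{abstract}

\maketitle

\section{Introduction and Main Results}

We prove that {\it for every large parameter the momentum of the standard map spreads, at all times, at least at the rate predicted by Chirikov}. Behind this is a decomposition: {\it on the stochastic sea the momentum is asymptotically the sum of a Brownian motion with Chirikov's diffusion coefficient and of an independent term}.

\subsection{Standard map}

The map
$$
f_k(x,y)=(x+y+k\sin 2\pi x,\ y+k\sin 2\pi x)
$$
acts on the cylinder $(\R/\Z)\times\R$, where $x$ is the angle and $y$ is the momentum of a kicked rotor. It descends to the torus $\T^2$ and preserves the area $\Leb$. Along an orbit $(x_n,y_n)$ on the cylinder,
$$
y_n-y_0=k\sum_{j=0}^{n-1}\sin 2\pi x_j ,
$$
and the right hand side is a function on $\T^2$. If the angles were independent and uniformly distributed, this would be a random walk with variance $k^2n/2$. Chirikov argued that for large $k$ they behave as if they were. This {\it random phase approximation} underlies the physical theory of chaotic transport \cite{Ch,RW}.

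\smallskip
{\bf Main Question.} ({\it Chirikov} \cite{Ch}) {\it For a fixed large $k$, does the momentum of chaotic orbits diffuse as $n\to\infty$, and is the rate close to $k^2/2$?}
\smallskip

The rigorous results known to us either change the system or limit the time. Statistical properties have been established for randomly perturbed standard maps \cite{BXY} and for compositions with growing parameters \cite{Bl}. For the standard map itself, Blumenthal, De Simoi and Zhang \cite{BDZ} proved a central limit theorem as $k\to\infty$ with $n=o(k^{1/4})$. Dolgopyat, Fayad and Okunev \cite{DFO} obtained long but finite time results for periodically repeated random maps.

Until recently it was not known that the chaotic orbits have positive area. Duarte \cite{Du} found elliptic islands for a residual set of large parameters. For such a set of parameters Gorodetski \cite{Go} proved that the {\it stochastic sea}, the set where the top Lyapunov exponent $\lambda(z)$ is positive, has Hausdorff dimension two. Positivity of its area for all large $k$, conjectured by Sinai, was proved in the preprint \cite{OA}. Slijep\v{c}evi\'c then obtained the following bound for the entropy $h(f_k)$ of the area. Put $M=2\pi k+4$, so that $0\le\lambda\le\log M$.

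\smallskip
\noindent{\bf Theorem A (Slijep\v{c}evi\'c, \cite{Sl}).} {\it If $k\ge\exp(2^{50000})$, then $h(f_k)\ge\log M-2^{430}$.}
\smallskip

This theorem, from a recent preprint, is the only result specific to the standard map that we use. It implies that the main part of the sea,
$$
\cS=\{z\in\T^2:\ \lambda(z)>0.95\log M\},
$$
has area $1-O(1/\log k)$. Let $\mu$ be the normalized area on $\cS$. A Hopf argument shows that $\mu$ is ergodic (Proposition \ref{p.erg}).

Entropy bounds do not by themselves control transport. Chaotic orbits can stay near islands for a long time, and no useful bound on the tail of these sojourn times is known. Our results need no such bound.

\begin{Thm}\label{t.var}
There exist $k_0$ and $C$ such that for all $k\ge k_0$ and all $n\ge1$
$$
\int(y_n-y_0)^2\,d\mu\ \ge\ \Big(1-\frac{C}{\log k}\Big)\frac{k^2n}{2}.
$$
More generally, for every finite sequence of real numbers $a_j$,
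$$
\int\Big(\sum_j a_j\sin2\pi x_j\Big)^2d\mu\ \ge\ \Big(1-\frac{C}{\log k}\Big)\frac12\sum_j a_j^2 .
$$
Both inequalities also hold with $\Leb$ in place of $\mu$.
\end{Thm}

The second inequality says that the spectral measure of $\sin 2\pi x$ dominates the constant density $\frac12-O(1/\log k)$. Its total mass is $\frac12+O(1/\log k)$. Hence the power spectrum of the force is white noise up to a relative error $O(1/\log k)$ in total variation.

The same rate is visible on individual orbits.

\begin{Thm}\label{t.lil}
There exist $k_0$ and $C$ such that for all $k\ge k_0$, almost every orbit in $\cS$, and both choices of sign,
$$
\limsup_{n\to\infty}\frac{\pm y_n}{k\sqrt{n\log\log n}}\ \ge\ 1-\frac{C}{\log k}.
$$
At the same time $y_n/n\to0$ and $\liminf_{n\to\infty}|y_n-y_0|=0$.
\end{Thm}

For independent uniform angles the upper limit would be exactly $1$.

\subsection{The Brownian component of the momentum}

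The next theorem explains these bounds. It is an exact limit theorem, with $k$ fixed and $n\to\infty$.

\begin{Thm}\label{t.bm}
There exist $k_0$ and $C$ such that for every $k\ge k_0$ there are a number $D_k$ and a bounded measurable function $g$ on $\cS$ with
$$
\Big|D_k-\frac{k^2}{2}\Big|\le\frac{Ck^2}{\log k},\qquad \int|k\sin2\pi x-g|\,d\mu\le\frac{Ck}{\log k},
$$
for which the following holds. Put
$$
B_t=\sum_{0\le j<t}g\circ f_k^j,\qquad R_t=\sum_{0\le j<t}(k\sin 2\pi x-g)\circ f_k^j,
$$
so that $y_n-y_0=B_n+R_n$. All laws below are taken with respect to $\mu$.

1. The processes $t\mapsto B_{nt}/\sqrt n$ converge in law to a Brownian motion with variance $D_kt$.

2. They are asymptotically independent of the processes $t\mapsto R_{nt}/\sqrt n$. That is, if $U_n=n^{-1/2}\sum_pa_pB_{nt_p}$ and $V_n=n^{-1/2}\sum_pb_pR_{nt_p}$ are fixed finite linear combinations, then
$$
\int e^{\ii(U_n+V_n)}d\mu-\int e^{\ii U_n}d\mu\int e^{\ii V_n}d\mu\ \to\ 0 .
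$$

3. The distribution function of $(y_n-y_0)/\sqrt n$ differs by a uniform $o(1)$ from that of the convolution of the normal law $N(0,D_k)$ with the law of $R_n/\sqrt n$. In particular, for every $t>0$,
$$
\limsup_{n\to\infty}\ \sup_{a\in\R}\ \mu\big\{|y_n-y_0-a|\le t\sqrt{D_kn}\big\}\le\frac1{\sqrt{2\pi}}\int_{-t}^te^{-s^2/2}ds .
$$
\end{Thm}

So the lower bound in Theorem \ref{t.var} is not produced by a few fast orbits, and the remainder can never cancel the Brownian part.

We prove no upper bound for $R_n$, and in this sense we answer the Main Question from one side only. For the whole torus no diffusive upper bound can hold for all large $k$. Just above each integer there are parameters with {\it accelerator islands}, on which $|y_n|$ grows linearly \cite{Ch}. Sticking to these islands is expected to produce superdiffusion in the sea as well \cite{Ka}.

\smallskip
{\bf Problem.} {\it Is $R_n/\sqrt n$ tight for most large $k$? Is it small compared with $k$?}
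\smallskip

This seems close to the conjecture, recalled in \cite{Go}, that $f_k$ is ergodic for most large $k$. We do not prove that conjecture.

\subsection{Reversing the kicks}

At most times $j$, a chaotic orbit has a companion in which $x_j$ is replaced by approximately $-x_j$ and the other angles barely move. Passing to the companion reverses one kick. Since the derivative of $f_k$ is even in $x$, this operation almost preserves area. Almost is not enough, because any fixed bias per step eventually exceeds $\sqrt n$. We therefore construct an approximation $\psi$ of the force such that $\psi\,d\mu$ is {\it exactly} odd under the reversal. The main estimate says that the reversals at all other times together have a small influence on $\psi$. To prove it we put all the reversals into one holomorphic family over a polydisc.

Several ideas come from earlier work. Describing orbits by their integer kicks is the anti-integrable approach of Aubry and Abramovici \cite{AA}. Solving boundary value problems along stretches of nearly maximal growth is a tool of \cite{OA,Sl}. The last step is Stein's method of exchangeable pairs \cite{St}; homoclinic transformations were used in a similar way by Gordin \cite{Gd}. The form of Theorem \ref{t.bm} is modelled on H\'ajek's convolution theorem \cite{Ha}.

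Section \ref{s.green} contains estimates for the linearized equation. The reversals are constructed in Section \ref{s.flip}, and their Jacobian is computed in Section \ref{s.jac}. The function $\psi$ is built in Section \ref{s.psi}. Theorems \ref{t.var} and \ref{t.bm} are proved in Section \ref{s.proof}, and Theorem \ref{t.lil} in Section \ref{s.lil}.

\section{Green's matrices of the linearized equation}\label{s.green}

From now on $k$ is large, $f=f_k$, and $C$ and $O(\cdot)$ refer to absolute constants. Put
$$
\delta=1-\frac{h(f)}{\log M},\qquad \eps=\delta+M^{-1/4}.
$$
Theorem A gives $\eps=O(1/\log k)$, and we will prove the theorems with $\eps$ in place of $1/\log k$. By Pesin's formula $h(f)=\int\lambda\,d\Leb$ \cite{BP}. The function $1-\lambda/\log M$ is non-negative, and $\cS$ is the set where it is less than $0.05$. Therefore
\begin{equation}\label{e.area}
\Leb(\cS)\ge1-20\delta,\qquad \int\Big(1-\frac{\lambda}{\log M}\Big)d\mu\le\delta .
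\end{equation}

\subsection{Orbits as sequences}

For $z\in\T^2$ write $f^l(z)=(x_l,y_l)$, $l\in\Z$. Since $y_l=x_l-x_{l-1}$, each pair $(x_{l-1},x_l)$ is a system of area preserving coordinates. Let $\phi(x)=2x+k\sin2\pi x$ and $v=\phi'$. A real sequence $(q_l)$ lifts the angles of an orbit if and only if all the numbers
\begin{equation}\label{e.orbit}
m_l=\phi(q_l)-q_{l-1}-q_{l+1}
\end{equation}
are integers. Tangent vectors correspond to solutions of
\begin{equation}\label{e.lin}
u_{l+1}+u_{l-1}=v(x_l)u_l .
\end{equation}
As $|v|\le M-2$, the quantity $\max(|u_l|,|u_{l+1}|)$ changes by a factor at most $M$ in one step.

For almost every $z\in\cS$, Oseledets' theorem provides solutions $u^+$ and $u^-$ with
$$
\log\max(|u^\pm_l|,|u^\pm_{l+1}|)=\mp\lambda(z)l+o(|l|)\quad\text{as } |l|\to\infty .
$$
We normalize their Wronskian by $u^-_{l+1}u^+_l-u^-_lu^+_{l+1}=1$.

\subsection{Temperedness}

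Let $\Lambda\subset\Z$ be an interval. Let $H=H(z)$ be the symmetric tridiagonal matrix indexed by $\Lambda$, with diagonal entries $v(x_l)$ and off-diagonal entries $-1$. When $\Lambda$ is finite, we subtract a fixed $\theta\in[0,1]$ from the first and the last diagonal entry. For a matrix $X$ indexed by $\Lambda$ put
$$
\kappa_p(X)=\sum_l M^{0.9|l-p|}|X(l,p)|,\qquad \|X\|=\sup_p\kappa_p(X).
$$
Then $\kappa_p(XY)\le\|X\|\kappa_p(Y)$.

A {\it Green's matrix} of $H$ is a symmetric matrix $G$ with $HG=I$ and $\kappa_p(G)<\infty$ for every $p$. It satisfies $G(H\xi)=\xi$ for every bounded $\xi$, and hence it is unique. Put
$$
K_p(z)=M^{0.9}\kappa_p(G),
$$
and $K_p(z)=\infty$ if there is no Green's matrix. For $\Lambda=\Z$ and almost every $z\in\cS$ we have $G(l,p)=u^-_lu^+_p$ for $l\le p$.

\begin{Lm}\label{l.temp}
If $K_j\le4$, then $\kappa_p(G)\le40M^{-0.9+0.1|p-j|}$ for every $p\in\Lambda$.
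\end{Lm}

\begin{proof}[Proof of Lemma \ref{l.temp}]
Let $\kappa=\kappa_j(G)\le4M^{-0.9}$. Since $|G(j\pm1,j)|\le4M^{-1.8}$, the identity $(HG)(j,j)=1$ gives $|G(j,j)|\ge1/(2M)$. By symmetry assume that $d=p-j>0$.

Put $w_l=G(l,j)/G(j,j)$ for $l\le j$, and continue $w$ to the right by the equations $(Hw)_l=0$. Since $w_j=1$ and $|w_{j-1}|\le1$, we have $|w_l|\le M^{l-j}$ for $l\ge j$.

For $r\ge j$, the column $G(\cdot,r)$ solves the same equations at the sites $l<r$, and it tends to zero if $l\to-\infty$. These conditions determine a sequence up to a factor; when $\Lambda$ is unbounded below, this follows from the constancy of the Wronskian. Hence $G(l,r)=w_lG(j,r)$ for $l\le r$.

We split the sum defining $\kappa_p(G)$ into three parts, using $|G(j,p)|\le M^{-0.9d}\kappa$.
\begin{itemize}
\item For $l\ge p$ we have $G(l,p)=w_pG(j,l)$. These terms contribute at most $M^{0.1d}\kappa$.
\item The terms with $j\le l<p$ contribute at most $\kappa\sum_{e=0}^{d-1}M^{0.1e}\le M^{0.1d}\kappa$.
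\item For $l<j$ we have $|w_l|\le2M|G(l,j)|$. These terms contribute at most $2M\kappa^2\le8M^{0.1}\kappa$.
\end{itemize}
The total is at most $10M^{0.1d}\kappa$.
\end{proof}

\subsection{Most times are good}

Call $z\in\cS$ {\it forward good} if $|u^+_l|\le M^{-0.95l}|u^+_0|$ for all $l\ge0$. Call it {\it backward good} if $|u^-_{-l}|\le M^{-0.95l}|u^-_0|$ for all $l\ge0$.

\begin{Lm}\label{l.good}
Every invariant set $A\subset\cS$ of positive area contains a set of positive area of forward good points, and one of backward good points. Moreover, $\mu\{K_0>1/2\}\le60\delta$ for $\Lambda=\Z$.
\end{Lm}

\begin{proof}[Proof of Lemma \ref{l.good}]
Let $U_l=\max(|u^+_l|,|u^+_{l+1}|)$ and $a(z)=1-\log_M(U_0/U_1)\ge0$. The mean $\delta_A$ of $a$ over $A$ equals the mean of $1-\lambda/\log M$, so $\delta_A<0.05$. By the maximal ergodic inequality, outside a fraction $20\delta_A<1$ of $A$ we have $\sum_{i<l}a(f^iz)\le0.05\,l$ for all $l\ge1$. This means that $U_l\le M^{-0.95l}U_0$. In particular $U_1<U_0$, so $U_0=|u_0^+|$ and $z$ is forward good. The backward case is symmetric.

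Suppose that $z$ is forward good and that $z$ and $f(z)$ are backward good. By \eqref{e.area}, this fails on a set of $\mu$-measure at most $60\delta$. From
$$
1/G(0,0)=u_1^-/u_0^--u_1^+/u_0^+
$$
we get $|G(0,0)|\le2M^{-0.95}$. Also $|G(l,0)|\le M^{-0.95|l|}|G(0,0)|$. Hence $K_0\le6M^{-0.05}\le1/2$.
\end{proof}

\section{Reversing the kicks}\label{s.flip}

In this section we deform an orbit simultaneously at finitely many times $j$ with $K_j\le4$. Nothing is assumed about the orbit at the other times.

\subsection{A holomorphic family}

Fix $z$, $\Lambda$, and a finite non-empty set $J\subset\Lambda$ with $K_j(z)\le4$ for $j\in J$. Put
$$
d_l=\dist(l,J),\qquad \rho_l=M^{-1/2-d_l/4}.
$$
By Lemma \ref{l.temp},
\begin{equation}\label{e.small}
\kappa_p(G)\,M\rho_p\le40M^{-0.4-0.15d_p}.
\end{equation}
Let $\cP$ be the polydisc of complex sequences $\sigma$ with $|\sigma_j-1|<4$ for $j\in J$ and $\sigma_l=1$ for $l\notin J$. For complex numbers $s$ and $t$ define
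$$
\cN_l(s,t)=ks\sin(2\pi x_l)(\cos2\pi t-1)+k\cos(2\pi x_l)(\sin2\pi t-2\pi t).
$$
This function interpolates between the two signs. For $s=\pm1$ and any lift $q_l$ of $x_l$,
\begin{equation}\label{e.interp}
\begin{aligned}
\phi(sq_l+t)&=s\phi(q_l)+v(x_l)t+\cN_l(s,t),\\
v(sq_l+t)&=v(x_l)+\partial_t\cN_l(s,t).
\end{aligned}
\end{equation}
For $|s|\le5$ and $|t|\le1$, the function $\partial_t^i\cN_l$ and its derivative in $s$ are $O(M|t|^{2-i})$ for $i=0,1,2$. Consider the system
\begin{equation}\label{e.main}
(H\xi)_l+\cN_l(\sigma_l,\xi_l)=r_l,\qquad l\in\Lambda .
\end{equation}

\begin{Prop}\label{p.def}
Let $\sigma\in\cP$, and let $r$ be a complex sequence with $|r_l|<8$ that vanishes where $d_l>1$.

1. The system \eqref{e.main} has exactly one solution with $|\xi_l|\le3\rho_l$ for all $l$. This solution satisfies $|\xi_l|\le\rho_l$, is holomorphic in $(\sigma,r)$, and is real for real $(\sigma,r)$.

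2. Let $B$ be the diagonal matrix with entries $\partial_t\cN_l(\sigma_l,\xi_l)$. Then $H+B$ has a Green's matrix $G'$, holomorphic in $(\sigma,r)$. There is a matrix $\overline G$, independent of $(\sigma,r)$, such that for all $l$ and $p$
$$
|G'(l,p)-G(l,p)|\le\overline G(l,p),\qquad \kappa_p(\overline G)\le CM^{-0.4}\kappa_p(G).
$$
\end{Prop}

\begin{proof}[Proof of Proposition \ref{p.def}]
We solve the equivalent equation $\xi=Gr-G\cN(\sigma,\xi)$ in the norm $\sup_l|\xi_l|/\rho_l$. We use the inequalities
$$
|G(l,p)|\le\kappa_p(G)M^{-0.9|l-p|},\qquad \rho_p\le M^{|l-p|/4}\rho_l .
$$
If $d_p\le1$, then $\kappa_p(G)\le40M^{-0.8}\le40M^{-0.05}\rho_p$. Hence $Gr$ has norm $O(M^{-0.05})$.

On the ball of radius $3$, the map $\xi\mapsto G\cN(\sigma,\xi)$ has Lipschitz constant at most
$$
C\sup_l\sum_p\kappa_p(G)M\rho_p\,M^{-0.65|l-p|}\le CM^{-0.4},
$$
by \eqref{e.small}, and it vanishes at $0$. So the right hand side of the equation is a contraction of this ball into the unit ball. Its iterates are holomorphic in $(\sigma,r)$ and converge uniformly. This proves the first part.

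The entries of $B$ are bounded by those of the diagonal matrix $\overline B$ with entries $CM\rho_l$. Let $|G|$ be the matrix with entries $|G(l,p)|$. By \eqref{e.small}, $\big\||G|\overline B\big\|\le CM^{-0.4}$. It remains to put
$$
G'=\sum_{\nu\ge0}(-GB)^\nu G,\qquad \overline G=\sum_{\nu\ge1}(|G|\overline B)^\nu|G| . \qedhere
$$
\end{proof}

\subsection{Ergodicity of the sea}

We recall two facts from Pesin theory. The set where $\lambda>0$ is, modulo null sets, a countable union of ergodic components of positive area \cite{BP}. Two such components coincide if each has a subset of positive area whose unstable manifolds all cross transversally the stable manifolds of a subset of positive area of the other. The second fact is the Hopf argument; see \cite{RRTU} or \cite[Section 3]{BCS}.

\begin{Prop}\label{p.erg}
The measure $\mu$ is ergodic. It is invariant under $z\mapsto-z$.
\end{Prop}

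\begin{proof}[Proof of Proposition \ref{p.erg}]
Let $z$ be forward good and take $\Lambda=[1,\infty)$. The Green's matrix is $G(l,p)=w_lu^+_p/u_0^+$ for $l\le p$, where $w$ solves \eqref{e.lin} with $w_0=0$ and $w_1=1$. Hence $K_1\le\sum_{l\ge1}M^{-0.05l}\le1$.

Apply Proposition \ref{p.def} with $J=\{1\}$, $\sigma=1$, $r_1=s\in[-1,1]$ and $r_l=0$ for $l>1$. By \eqref{e.interp}, the sequence $q_0+s,\ q_1+\xi_1,\ q_2+\xi_2,\dots$ lifts a forward orbit. These orbits approach the orbit of $z$ at a uniform exponential rate, so they form an arc of its stable manifold. The arc contains a graph $x_1=a(x_0)$ over $[-1/8,1/8]$, and $|a'|=|G'(1,1)|\le1$.

In the same way, the unstable manifold of a backward good point contains a graph $x_{-1}=b(x_0)$ over $[-1/8,1/8]$ with $|b'|\le1$. The two arcs meet where $\phi-a-b$ is an integer. This function has derivative at least $k$ on $[-1/8,1/8]$, so they meet transversally. By Lemma \ref{l.good}, any two ergodic components in $\cS$ coincide.

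Finally, $z\mapsto-z$ commutes with $f$ and preserves the area and $\lambda$.
\end{proof}

\subsection{The involutions}

Now let $\Lambda=\Z$. We also allow $\Lambda=[-n,n]$ with $n\ge2$ and $J=\{0\}$; in that case we put $\xi_{\pm(n+1)}=\theta\xi_{\pm n}$.

To single out the lifts of the angles near time $j$, define
$$
L_j(z)=\max\Big\{K_j(z),\ \max_{|l-j|\le1}\big(5+M^{1/4}(\dist(x_l,\Z)-\tfrac12)\big)\Big\}.
$$
Suppose that $L_j(z)\le4$ for all $j\in J$. Choose lifts $q_l$ such that $|q_l|\le\frac12-M^{-1/4}$ whenever $d_l\le1$. This fixes the integers $m_j=m_j(z)$ for $j\in J$. For $\sigma\in\cP$ put
$$
r_l(\sigma)=(\sigma_{l-1}-\sigma_l)q_{l-1}+(\sigma_{l+1}-\sigma_l)q_{l+1},
$$
which involves only the lifts $q_l$ with $d_l\le1$. Let $\xi(\sigma)$, $B(\sigma)$ and $G_\sigma$ be the objects given by Proposition \ref{p.def} for $r=r(\sigma)$.

Suppose that all $\sigma_l$ are $\pm1$, and put $q^\sigma_l=\sigma_lq_l+\xi_l$. By \eqref{e.orbit} and \eqref{e.interp}, the system \eqref{e.main} is then equivalent to
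\begin{equation}\label{e.flip}
\phi(q_l^\sigma)-q^\sigma_{l-1}-q^\sigma_{l+1}=\sigma_lm_l,\qquad l\in\Lambda .
\end{equation}
So $q^\sigma$ lifts the angles of a point $z^\sigma\in\T^2$, and $H(z^\sigma)=H(z)+B(\sigma)$. By uniqueness, $z^\sigma$ does not change if $J$ is enlarged.

Let $\sigma^j$ be the sequence equal to $-1$ at $j$ and to $1$ elsewhere. On the set $\{L_j\le4\}$ define
$$
\tau_j(z)=z^{\sigma^j},\qquad \tau=\tau_0 .
$$
For $\Lambda=\Z$ we have $\tau_j=f^{-j}\circ\tau\circ f^j$.

\begin{Lm}\label{l.comm}
Let $i,j\in J$.

1. If all $\sigma_l$ are $\pm1$, then $|L_i(z^\sigma)-L_i(z)|\le CM^{-1/4}$.

2. If $L_i(z)\le3$, then $\tau_i\tau_jz=z^{\sigma^i\sigma^j}$; in particular $\tau_i\tau_iz=z$. Moreover, $m_i(\tau_iz)=-m_i(z)$, and $m_i(\tau_jz)=m_i(z)$ for $j\ne i$.
\end{Lm}

\begin{proof}[Proof of Lemma \ref{l.comm}]
By Proposition \ref{p.def}, $K_i$ changes by $O(M^{-0.4})$. For $|l-i|\le1$ the distance from $q_l^\sigma$ to $\Z$ is $|q_l+\sigma_l\xi_l|$, and $|\xi_l|\le M^{-1/2}$. This proves the first part.

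In the second part $L_i(\tau_jz)\le4$, and $q^{\sigma^j}$ is an admissible choice of lifts near $i$. The claim about $m_i$ follows from \eqref{e.flip}. The point $\tau_i\tau_jz$ has a lift $\sigma^i_l\sigma^j_lq_l+\xi_l'$ with $|\xi'_l|\le2\rho_l$, and this lift satisfies \eqref{e.flip} for $\sigma=\sigma^i\sigma^j$. By uniqueness, $\xi'=\xi(\sigma^i\sigma^j)$.
\end{proof}

\subsection{Determinants}

By \eqref{e.small}, the matrix $X=GB(\sigma)$ satisfies $\|X\|\le CM^{-0.4}$ and $\sum_p\kappa_p(X)<\infty$. So it is of trace class, and $|\tr X^\nu|\le\|X\|^{\nu-1}\sum_p\kappa_p(X)$. Therefore
\begin{equation}\label{e.D}
\cD(\sigma)=\log\det(I+GB(\sigma))=\sum_{\nu\ge1}\frac{(-1)^{\nu+1}}{\nu}\tr\,(GB(\sigma))^\nu
\end{equation}
is holomorphic on $\cP$, and $\cD(1)=0$.

\begin{Lm}\label{l.det}
For $i\in J$ we have $|\partial\cD/\partial\sigma_i|\le CM^{-0.4}$ on $\cP$.
\end{Lm}

\begin{proof}[Proof of Lemma \ref{l.det}]
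Write $\partial=\partial/\partial\sigma_i$. Differentiating \eqref{e.main}, we see that $(H+B)\partial\xi$ is supported on $\{i-1,i,i+1\}$ and is $O(1+M\rho_i^2)=O(1)$. Apply $G_\sigma$ and use $\kappa_p(G_\sigma)\le2\kappa_p(G)$. As in the estimate of $Gr$ above, we get $|\partial\xi_l|\le CM^{-1/2-|l-i|/4}$. Hence $|\partial B(l,l)|\le CM^{1/2-|l-i|/4}$. By Lemma \ref{l.temp},
$$
|\partial\cD|=\Big|\sum_lG_\sigma(l,l)\,\partial B(l,l)\Big|\le C\sum_lM^{-0.9+0.1|l-i|}M^{1/2-|l-i|/4}\le CM^{-0.4}. \qedhere
$$
\end{proof}

On the set $\{L_i\le4\}$ define
$$
\cJ_i(z)=e^{-\cD(\sigma^i)}=\det\big(I+G(z)(H(\tau_iz)-H(z))\big)^{-1},\qquad \cJ=\cJ_0 .
$$
By Lemma \ref{l.det}, $\cJ_i=1+O(M^{-0.4})$. We have
$$
I+GB(\sigma')=\big(I+GB(\sigma)\big)\big(I+G_\sigma(B(\sigma')-B(\sigma))\big).
$$
So in the setting of Lemma \ref{l.comm}, part 2,
\begin{equation}\label{e.chain}
\cJ_i(\tau_jz)=\exp\big(\cD(\sigma^j)-\cD(\sigma^i\sigma^j)\big).
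\end{equation}
In particular $\cJ_i(\tau_iz)=1/\cJ_i(z)$.

\section{The Jacobian of the involution}\label{s.jac}

For $\Lambda=\Z$ the map $\tau$ is defined only on a measurable set. We compute its Jacobian by approximating it with smooth maps. Put
$$
\Omega=\{z\in\cS:\ L_0(z)<2,\ L_0(\tau z)<2\}.
$$

\begin{Prop}\label{p.jac}
Modulo null sets, $\tau$ is an involution of $\Omega$. For every bounded measurable $F$,
$$
\int_\Omega(F\circ\tau)\,\cJ\,d\mu=\int_\Omega F\,d\mu .
$$
\end{Prop}

\begin{proof}[Proof of Proposition \ref{p.jac}]
{\it Step 1.} We mark with the superscript $n$ the objects built for $\Lambda=[-n,n]$ and $J=\{0\}$. The set $\{L_0^n<3\}$ is open. On this set $\tau^n$ is smooth by the implicit function theorem, and injective by Lemma \ref{l.comm}.

In local lifts, $\tau^n$ preserves the two functions $q_{-n-1}-\theta q_{-n}$ and $q_{n+1}-\theta q_n$. Use the area preserving coordinates $(q_{-n-1}-\theta q_{-n},\,q_{-n})$. Then the Jacobian of this pair of functions is $w_{n+1}-\theta w_n$, where $w$ solves \eqref{e.lin} with $w_{-n-1}=\theta$ and $w_{-n}=1$. This number equals $\det H^n$. Hence
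$$
|\det D\tau^n(z)|=|\det H^n(z)/\det H^n(\tau^nz)|=\cJ^n(z),
$$
and for continuous $F\ge0$
\begin{equation}\label{e.fin}
\int_{\{L_0^n<3\}}(F\circ\tau^n)\,\cJ^n\,d\Leb\le\int F\,d\Leb .
\end{equation}

{\it Step 2.} Choose $\theta$ so that $u_1^-\ne\theta u_0^-$ and $u^+_{-1}\ne\theta u^+_0$ almost everywhere on $\cS$. This excludes only countably many values. The ratio
$$
|u^-_{n+1}-\theta u^-_n|/\max(|u_n^-|,|u^-_{n+1}|)
$$
is a fixed positive function evaluated at $f^nz$. By the Borel--Cantelli lemma, along a suitable subsequence of $n$ it is eventually larger than $1/n$ for almost every $z$. The same holds for $u^+$ at the left end. We pass to such a subsequence.

There are then numbers $\eta_\pm$ with $|\eta_\pm|\le e^{-2\lambda n+o(n)}$ such that the solutions $w^\pm=u^\pm-\eta_\pm u^\mp$ satisfy $w^\pm_{\pm(n+1)}=\theta w^\pm_{\pm n}$. Consequently
$$
G^n(l,p)=\frac{w^-_lw^+_p}{1-\eta_+\eta_-}\quad\text{for } l\le p,
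$$
and $G^n\to G$ entrywise. Moreover
$$
\sum_{l=0}^nM^{0.9l}|\eta_\pm u^\mp_{\pm l}|\le M^{0.9n}e^{-\lambda n+o(n)}\to0,
$$
so $L_0^n(z)\to L_0(z)$.

Suppose that $L_0(z)<3$. Every coordinatewise limit point of $\xi^n(\sigma^0)$ solves \eqref{e.main} on $\Z$ and is bounded by $\rho_l$. So it equals $\xi(\sigma^0)$, and $\tau^nz\to\tau z$. The entries of $G^nB^n$ converge and are bounded by $CM^{-0.4-0.15|p|-0.9|l-p|}$. Dominated convergence in \eqref{e.D} gives $\cJ^n(z)\to\cJ(z)$. By \eqref{e.fin} and Fatou's lemma,
\begin{equation}\label{e.ineq}
\int_{\cS\cap\{L_0<3\}}(F\circ\tau)\,\cJ\,d\Leb\le\int F\,d\Leb
\end{equation}
for continuous $F\ge0$, and hence for all Borel $F\ge0$.

{\it Step 3.} By \eqref{e.ineq}, preimages of null sets under $\tau$ are null. The orbits of $z$ and $\tau z$ are asymptotic, so $\tau z$ is generic for $\mu$ whenever $z$ is. The points outside $\cS$ that are generic for $\mu$ form a null set. Therefore $\tau z\in\cS$ for almost every $z\in\Omega$, and by Lemma \ref{l.comm} $\tau$ is an involution of $\Omega$ modulo null sets.

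For $F\ge0$, apply \eqref{e.ineq} to $F1_\Omega$ and to $(F\circ\tau)\cJ1_\Omega$. Since $(\cJ\circ\tau)\cJ=1$, this gives the two opposite inequalities.
\end{proof}

\section{An odd approximation of the force}\label{s.psi}

From now on $\Lambda=\Z$, and $\E$ denotes integration with respect to $\mu$. Let $\chi:\R\to[0,1]$ be equal to $1$ on $(-\infty,1]$, equal to $0$ on $[2,\infty)$, and affine in between. Define
$$
\psi(z)=\frac{m_0(z)}{k}\,\chi(L_0(z))\,\chi(L_0(\tau z))\,\cJ(z)^{1/2}
$$
if $L_0(z)\le4$, and $\psi(z)=0$ otherwise. Put
$$
\psi_j=\psi\circ f^j,\qquad X_j=\sin2\pi x_j,\qquad \Omega_j=f^{-j}\Omega .
$$
For a function $F$ on $\cS$, let $\nabla_jF=F-F\circ\tau_j$ on $\Omega_j$ and $\nabla_jF=0$ elsewhere.

\begin{Prop}\label{p.psi}
The function $\psi$ vanishes outside $\Omega$, and $|\psi|\le2$. Moreover:

1. $\E|\psi_j-X_j|\le C\eps$ and $|\E X_j^2-\frac12|\le C\eps$.

2. The measure $|\psi_j|\,d\mu$ is $\tau_j$-invariant, and for every bounded measurable $F$
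\begin{equation}\label{e.parts}
\E[\psi_jF]=\tfrac12\,\E[\psi_j\nabla_jF].
\end{equation}

3. On $\Omega_j$ we have $\nabla_j\psi_j=(2+O(M^{-0.4}))\psi_j$ and $\nabla_jX_j=2X_j+O(M^{-1/2})$. For $i\ne j$ we have $|\nabla_jX_i|\le CM^{-1/2-|i-j|/4}$.

4. For every $i$, almost everywhere,
\begin{equation}\label{e.infl}
\sum_{j\ne i}|\nabla_j\psi_i|\le CM^{-1/4}.
\end{equation}
\end{Prop}

The last property is the main estimate. It comes from the following form of the Schwarz lemma, in which the bound does not depend on the dimension.

\begin{Lm}\label{l.schwarz}
Let $F$ be holomorphic on the unit polydisc in $\mathbb{C}^p$, with $|F-F(0)|\le b$. Then $\sum_{j=1}^p|F(e_j/2)-F(0)|\le b$, where $e_1,\dots,e_p$ is the standard basis.
\end{Lm}

\begin{proof}[Proof of Lemma \ref{l.schwarz}]
By Cauchy's estimate, the homogeneous part $F_\nu$ of degree $\nu\ge1$ is bounded by $b$ on the polydisc. Average $F_\nu(\omega_1\zeta_1,\dots,\omega_p\zeta_p)$ over all choices of $\nu$-th roots of unity $\omega_1,\dots,\omega_p$. Only the monomials $c_{j\nu}\zeta_j^\nu$ survive. Hence $\sum_j|c_{j\nu}|\le b$, and the sum in question is at most $\sum_{\nu\ge1}2^{-\nu}b=b$.
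\end{proof}

\begin{proof}[Proof of Proposition \ref{p.psi}]
By \eqref{e.orbit}, $|m_0/k-X_0|\le2/k$, and so $|\psi|\le2$.

1. If $L_0(z)\le1/2$, then $L_0(\tau z)\le1$ and $\psi=X_0+O(M^{-0.4})$. The angles are uniformly distributed with respect to $\Leb$. So Lemma \ref{l.good} and \eqref{e.area} give $\mu\{L_0>1/2\}\le C\eps$ and $|\E X_0^2-\frac12|\le C\eps$.

2. By Lemma \ref{l.comm} and \eqref{e.chain}, $(\psi\circ\tau)\cJ=-\psi$ on $\Omega$. Both claims follow from Proposition \ref{p.jac}.

3. The first formula follows from $\psi\circ\tau=-\psi/\cJ$. The others follow from $|\xi_l|\le\rho_l$ with $J=\{j\}$.

4. Suppose first that $L_i(z)>3$, so that $\psi_i(z)=0$. Let $z\in\Omega_j$. If $\psi_i(\tau_jz)\ne0$, then $L_i$ and $L_j$ are both less than $2$ at $\tau_jz$. Lemma \ref{l.comm}, applied at $\tau_jz$, then gives $L_i(z)<3$, which is a contradiction. So all terms in \eqref{e.infl} vanish.

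Now let $L_i(z)\le3$. Let $J$ consist of $i$ and of any finite set of times $j\ne i$ with $z\in\Omega_j$. By Lemma \ref{l.comm} and \eqref{e.chain}, for $\sigma=1$ and for $\sigma=\sigma^j$ with $j\in J\setminus\{i\}$,
\begin{equation}\label{e.formula}
\psi_i(z^\sigma)=\frac{m_i(z)}{k}\,\chi\big(L_i(z^\sigma)\big)\,\chi\big(L_i(z^{\sigma^i\sigma})\big)\exp\frac{\cD(\sigma)-\cD(\sigma^i\sigma)}{2}.
\end{equation}
We apply Lemma \ref{l.schwarz} in the variables $\zeta_j=(1-\sigma_j)/4$, $j\in J\setminus\{i\}$. The point $\sigma^j$ corresponds to $e_j/2$.

Freeze $\sigma_i$ at $1$ or at $-1$. The function $G_\sigma(l,i)$ has oscillation at most $2\overline G(l,i)$. Multiply by the weights in the definition of $K_i$ and sum over $l$. We find that the changes of $K_i$ caused by the individual reversals $j$ add up to at most
$$
2M^{0.9}\kappa_i(\overline G)\le CM^{-0.4}.
$$
For $|l-i|\le1$ the function $q_l+\sigma_l\xi_l(\sigma)$ has oscillation at most $10M^{-1/2}$. So the changes of $M^{1/4}\dist(x_l,\Z)$ add up to at most $10M^{-1/4}$. Therefore
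$$
\sum_{j\in J\setminus\{i\}}\Big(|L_i(z^{\sigma^j})-L_i(z)|+|L_i(z^{\sigma^i\sigma^j})-L_i(z^{\sigma^i})|\Big)\le CM^{-1/4}.
$$

Finally, $\cD|_{\sigma_i=1}-\cD|_{\sigma_i=-1}$ is a holomorphic function of the remaining variables, and it is $O(M^{-0.4})$ by Lemma \ref{l.det}. So the changes of the exponent in \eqref{e.formula} add up to $O(M^{-0.4})$.

The factors in \eqref{e.formula} are bounded Lipschitz functions of these quantities, and the constants do not depend on $J$. This proves \eqref{e.infl}.
\end{proof}

We will also need an exponential moment bound.

\begin{Lm}\label{l.exp}
Let $I$ be a set of $p$ times and let $W=\sum_{j\in I}\psi_j$. Let $\Theta:\cS\to[0,1]$ be measurable. Assume that $\sum_{j\in I}|\nabla_j\Theta|\le A$, and that $\sum_{j\in I}\psi_j^2\le sp$ wherever $\Theta>0$. Then $\Phi(t)=\E[\Theta e^{tW}]$ satisfies
$$
|\Phi'(t)|\le|t|(s+CM^{-1/4})p\,\Phi(t)+2A\,\E e^{tW}.
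$$
In particular, $\E e^{tW}\le e^{3t^2p}$ for all real $t$.
\end{Lm}

\begin{proof}[Proof of Lemma \ref{l.exp}]
Put $F=\Theta e^{tW}$. Since $|e^a-e^b|\le|a-b|(e^a+e^b)/2$, on $\Omega_j$ we have
$$
|\nabla_jF|\le\tfrac12|t||\nabla_jW|\,(F+F\circ\tau_j)+|\nabla_j\Theta|\,(e^{tW}+e^{tW}\circ\tau_j).
$$
By \eqref{e.parts} and the invariance of $|\psi_j|\,d\mu$,
$$
|\Phi'(t)|\le|t|\,\E\Big[F\sum_{j\in I}\tfrac12|\psi_j||\nabla_jW|\Big]+2A\,\E e^{tW}.
$$
By parts 3 and 4 of Proposition \ref{p.psi}, the inner sum is at most $\sum_{j\in I}\psi_j^2+CM^{-1/4}p$. For the last claim take $\Theta=1$, $A=0$ and $s=4$.
\end{proof}

\section{The variance and the Brownian component: the proof}\label{s.proof}

For $l\in\Z$ put
$$
\alpha_l=\tfrac12\psi\,\nabla_0X_l,\qquad \beta_l=\tfrac12\psi\,\nabla_0\psi_l,\qquad V=\sum_l\big(|\nabla_0X_l|+|\nabla_0\psi_l|\big).
$$
By the invariance of $\mu$, $\E|\nabla_0\psi_l|=\E|\nabla_{-l}\psi_0|$. So Proposition \ref{p.psi} gives $\E V\le C$ and
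\begin{equation}\label{e.ab}
\E\alpha_0=\tfrac12+O(\eps),\quad \E\beta_0=\tfrac12+O(\eps),\quad \sum_{l\ne0}\big(\E|\alpha_l|+\E|\beta_l|\big)\le CM^{-1/4}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.var}]
Let $S=\sum_ja_jX_j$ and $W=\sum_ja_j\psi_j$. By \eqref{e.parts},
$$
\E[\psi_jX_{j+l}]=\E\alpha_l,\qquad \E[\psi_j\psi_{j+l}]=\E\beta_l .
$$
Since $|\sum_ja_ja_{j+l}|\le\sum_ja_j^2$, it follows from \eqref{e.ab} that both $\E[SW]$ and $\E W^2$ are equal to $(\frac12+O(\eps))\sum_ja_j^2$. Hence
$$
\E S^2\ge2\,\E[SW]-\E W^2\ge(\tfrac12-C\eps)\sum_ja_j^2 .
$$
The version for $\Leb$ follows from \eqref{e.area}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.bm}]
Put $\alpha=\sum_l\E\alpha_l$, $\beta=\sum_l\E\beta_l$ and $\gamma=\alpha/\beta$. Define
$$
g=k\gamma\psi,\qquad D_k=k^2\gamma^2\beta .
$$
The stated bounds on $D_k$ and $g$ follow from \eqref{e.ab} and Proposition \ref{p.psi}.

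Let $a$ and $b$ be step functions with bounded support in $[0,\infty)$, and write $a_j=a(j/n)$, $b_j=b(j/n)$. For $u\in[0,1]$ consider
$$
Y=\frac1{\sqrt n}\sum_j\big(ua_j\gamma\psi_j+b_j(X_j-\gamma\psi_j)\big),\qquad \Gamma(u)=\E e^{\ii Y}.
$$
By \eqref{e.parts},
$$
\Gamma'(u)=\frac{\ii\gamma}{2\sqrt n}\sum_ja_j\,\E\big[\psi_je^{\ii Y}(1-e^{-\ii\nabla_jY})\big].
$$
We use $1-e^{-\ii t}=\ii t+O(\min(|t|,t^2))$. With constants depending on $a$ and $b$, we have $|\nabla_jY|\le\mathrm{const}\cdot n^{-1/2}\,V\circ f^j$. So the error terms add up to at most $\mathrm{const}\cdot\E\min(V,V^2/\sqrt n)$, which tends to zero. The main terms add up to $-\E[e^{\ii Y}Q_n]$, where
$$
Q_n=\frac\gamma n\sum_l\sum_ja_j\big(ua_{j+l}\gamma\beta_l+b_{j+l}(\alpha_l-\gamma\beta_l)\big)\circ f^j .
$$
For each $l$ apply the $L^1$ ergodic theorem to the sum over $j$. The $L^1$ norms of $\alpha_l$ and $\beta_l$ are summable, so uniformly in $u$
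$$
Q_n\to\gamma\Big(u\gamma\beta\int a^2+(\alpha-\gamma\beta)\int ab\Big)=u\gamma^2\beta\int a^2\quad\text{in }L^1(\mu).
$$
Thus $\Gamma'(u)+u\gamma^2\beta\big(\int a^2\big)\Gamma(u)\to0$ uniformly in $u$, and
\begin{equation}\label{e.stein}
\Gamma(1)-\exp\Big(-\tfrac12\gamma^2\beta\int a^2\Big)\Gamma(0)\to0 .
\end{equation}

With $b=0$, this is the convergence of the finite dimensional distributions in part 1. By Lemma \ref{l.exp}, $\E(B_{n+p}-B_n)^4\le Ck^4p^2$. Since $g$ is bounded, Kolmogorov's criterion gives tightness. This proves part 1. With general $b$, \eqref{e.stein} gives part 2.

For part 3 take $a=b=ks\,1_{[0,1)}$ with $|s|\le T$. All the errors above are then $s^2\cdot o(1)$, uniformly in $s$. So by \eqref{e.stein}, the characteristic functions of the two laws in part 3 differ by $s^2\cdot o(1)$ on $[-T,T]$. The convolution has density at most $(2\pi D_k)^{-1/2}$. By Esseen's smoothing inequality \cite[XVI.3]{Fe}, the two distribution functions differ by at most $o(1)+C/(T\sqrt{D_k})$. Let $n\to\infty$ and then $T\to\infty$.

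Finally, a convolution with $N(0,D_k)$ gives an interval no more mass than $N(0,D_k)$ gives the centered interval of the same length.
\end{proof}

\section{The law of the iterated logarithm: the proof}\label{s.lil}

\begin{proof}[Proof of Theorem \ref{t.lil}]
Put $S_n=\sum_{0\le j<n}X_j$ and $b_n=\sqrt{n\log\log n}$. By Proposition \ref{p.erg}, $\E X_0=0$. So $S_n/n\to0$ almost everywhere by Birkhoff's theorem, and $\liminf|S_n|=0$ by Atkinson's recurrence theorem \cite{At}.

The function $\limsup S_n/b_n$ is invariant, so it is almost everywhere equal to a constant $\ell$. By symmetry, $\liminf S_n/b_n=-\ell$. Suppose that $\ell<c<1-C_2\eps$, where $C_2$ is a large absolute constant. We will construct disjoint events whose measures have an infinite sum. Below, $O_k(\cdot)$ indicates constants that depend on $k$.

{\it Step 1. A cutoff.} Fix an integer $N\ge1/\eps$ and put $n_i=N^i$. Choose $i_0$ so that, on a set of measure at least $0.9$, we have $|S_{n_i}|\le cb_{n_i}-1$ for all $i\ge i_0$. For large $i$ put
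$$
n=n_i,\qquad I=[n_{i-1},n)\cap\Z,\qquad p=|I|\ge(1-\eps)n,\qquad W=\sum_{j\in I}\psi_j .
$$
Define
$$
Z=\frac1p\sum_{j\in I}|\psi_j-X_j|+\Big|\frac1p\sum_{j\in I}X_j^2-\frac12\Big|,
$$
$$
\Theta=\chi\Big(\frac{Z}{C_1\eps}\Big)\,\chi\Big(2+\max_{i_0\le l<i}\big(|S_{n_l}|-cb_{n_l}\big)\Big).
$$
By the ergodic theorem and Proposition \ref{p.psi}, there is an absolute constant $C_1$ such that $\mu\{\Theta=1\}\ge0.8$ for large $i$. Where $\Theta>0$, both $\sum_{j\in I}\psi_j^2$ and $\sum_{j\in I}\psi_jX_j$ are equal to $(\frac12+O(\eps))p$.

By parts 3 and 4 of Proposition \ref{p.psi}, $\sum_{j\in I}|\nabla_jZ|\le C$. Also $|\nabla_jS_{n_l}|\le CM^{-(j-n_{i-1})/4}$ for $j\in I$ and $l<i$. Hence $\sum_{j\in I}|\nabla_j\Theta|=O_k(1)$.

Let $t\ge0$ satisfy $t^2p\le4\log(2\log n)$. Then $t\,\E e^{tW}\le t(2\log n)^{12}$, which tends to zero as $i\to\infty$. So Lemma \ref{l.exp} and Gronwall's inequality give, for large $i$,
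\begin{equation}\label{e.laplace}
\E[\Theta e^{tW}]\le2\exp\big((\tfrac14+C\eps)t^2p\big).
\end{equation}

{\it Step 2. A lower bound for the tail.} Fix a smooth non-decreasing function $\eta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
$$
F_a=\Theta\,\eta\Big(\frac{S_n-a}{\sqrt n}\Big),\qquad P(a)=\E F_a,\qquad \omega(a)=\sqrt{\log(2/P(a))}.
$$
Since $S_n$ is symmetrically distributed, $P(-\sqrt n)\ge0.3$, and so $\omega(-\sqrt n)\le2$.

By Proposition \ref{p.psi}, $|\nabla_jS_n|\le3$. Moreover, where $\Theta>0$,
$$
\sum_{j\in I}\tfrac12\psi_j\nabla_jS_n\ge(\tfrac12-C\eps)p .
$$
So \eqref{e.parts} and Taylor's formula for $\eta$ give
\begin{equation}\label{e.low}
\E[WF_a]\ge-(\tfrac12-C\eps)\,p\,P'(a)-O_k(1).
\end{equation}

Assume that $P(a)\ge1/\log n$, and take $t=2\omega/\sqrt p$. By Jensen's inequality,
$$
\exp\big(t\,\E[WF_a]/P\big)\le\E[\Theta e^{tW}]/P .
$$
Together with \eqref{e.laplace}, this gives
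\begin{equation}\label{e.up}
\E[WF_a]\le P\Big(\frac{\omega^2}{t}+(\tfrac14+C\eps)tp\Big)\le(1+C\eps)\,P\omega\sqrt p .
\end{equation}
Since $P'=-2\omega\omega'P$ and $\omega\ge\sqrt{\log 2}$, the inequalities \eqref{e.low} and \eqref{e.up} imply
$$
\omega'(a)\le\frac{1+C\eps}{\sqrt n}+O_k\Big(\frac{\log n}{n}\Big)\le\frac{1+C_2\eps}{\sqrt n}
$$
for large $i$. This fixes $C_2$.

Choose $c'$ with $c(1+C_2\eps)<c'<1$, and integrate from $-\sqrt n$. For large $i$ we get $\omega(a)\le c'\sqrt{\log\log n}$, as long as $a\le cb_n$ and the assumption $P\ge1/\log n$ has held up to $a$. This bound itself implies $P(a)>1/\log n$. By continuity it therefore holds up to $a=cb_n$, and
$$
P(cb_n)\ge(\log n)^{-c'^2}=(i\log N)^{-c'^2}.
$$

{\it Step 3.} Where $F_{cb_n}>0$, we have $S_{n_i}>cb_{n_i}$ and $|S_{n_l}|<cb_{n_l}$ for $i_0\le l<i$. These events are disjoint for different $i$. By Step 2 their measures have an infinite sum, which is impossible. Hence $\ell\ge1-C_2\eps$.
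\end{proof}

\end{document}
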